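# Learning sparse nonlinear diffusions from a trajectory of logarithmic length in near-quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe one trajectory of a $d$-dimensional diffusion whose smooth drift is unknown and has an interaction graph of bounded degree. The drift is either periodic or a bounded nonlinear perturbation of a stable Ornstein–Uhlenbeck drift. We show that the graph can be recovered from $O(\log d)$ snapshots in $O(d^2\log d)$ operations, whatever the order of the interactions. The drift can then be estimated at the minimax rate, which does not depend on $d$. We assume no parametric form, mixing, stationarity, restricted eigenvalue condition or irrepresentability. The main step is a structure theorem: two quantities that can be measured from pairs of coordinates may miss an edge, but they must connect the endpoints of most edges by short paths.

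## 1. Introduction

Consider
$$dX_t=b(X_t)\,dt+dW_t,\qquad X_t\in\mathbb R^d, \tag{1}$$
where each $b_i$ depends on at most $k$ coordinates. We ask whether $b$ and its interaction graph can be learned efficiently from one trajectory of length $T\ll d$.

### 1.1 Previous results

*Linear drift.* Bento, Ibrahimi and Montanari [2, 3] recover the graph with $T=O(\log d)$, assuming contractivity and irrepresentability. Lasso error bounds were proved in [6, 12]. Dexheimer and Strauch [10] obtained the minimax rate $s\log(ed^2/s)/T$ for $s$-sparse drift matrices, allowing Lévy noise. Dexheimer and Jeszka [9] extended this to discrete observations.

*Nonlinear drift.* The high-dimensional results in [1, 7, 15, 20] require a known parametric family, quantitative ergodicity or concentration hypotheses, and an eigenvalue condition on the information matrix. A dictionary representing all interactions among $k$ coordinates has order $d^k$ elements. Nonparametric theory, such as [16], treats the dimension as fixed. Optimal estimation in general diffusion models is raised in the outlook of [10]. The nonparametric high-dimensional problem is raised in [2].

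*Glauber dynamics.* Building on [4], Gaitonde, Moitra and Mossel [13] learn bounded-degree binary Markov random fields of any order from Glauber dynamics in time $O(d^2\log d)$, without mixing. Gaussian Glauber dynamics are treated in [17, 19]. These methods use updates that resample one site while the others stay fixed. A diffusion has no such updates.

### 1.2 New results

Let $S_i=\{i\}\cup\{j:\partial_jb_i\not\equiv0\}$. Fix integers $k\ge2$ and $\beta\ge12$, and a number $B\ge2$. Let $\mathcal B_d$ be the class of drifts satisfying the following three conditions.

1. Each $S_i$ has at most $k$ elements, and each $j$ belongs to at most $k$ of the sets $S_i$.
2. We have $b\in C^\beta$ and $|b_i(0)|\le B$. All partial derivatives of $b_i$ of orders $1,\dots,\beta$ are bounded by $B$.
3. One of the following holds, and we know which.
   - **(P)** The drift is $2\pi$-periodic in each coordinate. Here $X_0$ is arbitrary.
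   - **(O)** We have $b(x)=-Ax+f(x)$, with $\sup_{i,x}|f_i(x)|\le B$ and $\|e^{-tA}\|_{\infty\to\infty}\le Be^{-t/B}$. Here either $\|X_0\|_\infty\le B$ or $X$ is stationary.

The nonlinearity need not be small. The class includes noisy Kuramoto networks, recurrent neural networks and low-temperature Langevin dynamics.

Let $\|\cdot\|$ be the $L^2$ norm for the uniform probability on $[-\pi,\pi]^d$, and let $E_j$ average over $x_j$. The *influence* of $j$ on $i$ is $I_{ij}=\|b_i-E_jb_i\|^2$. Let $\mathcal B_d(\alpha)$ consist of those $b\in\mathcal B_d$ with $I_{ij}\ge\alpha^2$ whenever $j\in S_i\setminus\{i\}$.

**Theorem 1.** For every $\alpha\in(0,1)$ there are constants $h>0$ and $C_\alpha$, depending only on $k,\beta,B,\alpha$, and an algorithm with the following properties. Let $d\ge2$, $\varepsilon\in(0,1)$ and $n\ge C_\alpha\log(d/\varepsilon)$. The algorithm reads the snapshots $X_{m+rh}$, for $1\le m\le n$ and $0\le r\le6$. It performs at most $C_\alpha d^2n$ operations and returns sets $\hat S_i$ and functions $\hat b_i$. For every $b\in\mathcal B_d$, with probability at least $1-\varepsilon$:

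- (a) $\frac1d\sum_i\|\hat b_i-b_i\|^2\le\alpha^2$;
- (b) if $b\in\mathcal B_d(\alpha)$, then $\hat S_i=S_i$ for every $i$.

**Theorem 2.** Let $\alpha\le1/4$ and $d\ge\max(k,17)$, and suppose that $(X_t)_{t\le T}$ is observed. The following hold in each of the cases (P) and (O).

- (a) If $T\le\log(d-1)/(4\alpha^2)$, every estimator of $(S_i)$ fails with probability at least $1/2$ for some $b\in\mathcal B_d(\alpha)$.
- (b) If $T\ge C_\alpha\log d$, then, with constants independent of $d$ and $T$,
$$\inf_{\hat b}\ \sup_{b\in\mathcal B_d(\alpha)}\ \max_i\ \mathbb E\|\hat b_i-b_i\|^2\asymp T^{-2\beta/(2\beta+k)}.$$
The rate is attained by the algorithm of Theorem 1 followed by piecewise polynomial least squares.

In both lower bounds we take $X_0=0$. To my knowledge, Theorem 1 is the first guarantee for learning general sparse nonlinear diffusions in time $d^{o(k)}$.

*Time dependence is what makes this possible.* Let $\zeta\in\{\pm1\}^d$ have law proportional to $1+\frac12\prod_{j\in S}\zeta_j$, with $|S|=k$. Finding $S$ from independent copies of $\zeta$ is the sparse noisy parity problem, for which all known algorithms take time $d^{\Omega(k)}$ (see [13]). Given $\zeta$, draw the $x_j$ independently with densities proportional to $1+\zeta_j\cos x_j$. Then $x$ has density $p\propto1+\frac12\prod_{j\in S}\cos x_j$, the invariant density of (1) for $b=\frac12\nabla\log p$. So learning our class from independent equilibrium samples is at least as hard as sparse noisy parity.

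*Some confinement is necessary.* For $b=\nabla\log\cosh(x_1+x_2)$ and $X_0=0$, Girsanov's formula shows that the law of $X$ is the average of the laws with constant drifts $(1,1)$ and $(-1,-1)$. Its graph cannot be distinguished from the empty graph.

*Limitations.* The constants are large, and I have not optimized the smoothness requirement. The noise is Brownian. The theorems do not replace the sharp dependence on sparsity obtained for linear drift in [9, 10].

### 1.3 Idea of the proof

Define
$$\omega_{ij}=\partial_ib_j-\partial_jb_i,\qquad \Phi=\tfrac12\left(|b|^2+\operatorname{div}b\right).$$
The curl $\omega$ and the gradient of $\Phi$ are the reciprocal characteristics of Krener [14] and Clark [8]. We detect $\omega_{ij}$ and $\partial_i\partial_j\Phi$ from the pair $(X^i,X^j)$. As in [13], we multiply two consecutive local statistics to prevent cancellation of signs. As in [18], fresh noise takes the place of mixing.

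These quantities can miss a true edge. For example, take $V=\cos(x_1-x_2)$ and
$$b=\left(\partial_1V,\ \partial_2V,\ (5-\Delta V-|\nabla V|^2)^{1/2}\right).$$
Then $\omega_{12}=0$ and $\Phi$ is constant. The structure theorem of Section 5 shows that, nevertheless, most nodes $i$ have all of $S_i$ within bounded distance in the detected graph. A local search solves those nodes. The theorem then applies again to the remaining nodes, so their number halves in each round.

## 2. The algorithm

In case (P) we regard $X$ as torus-valued. For $M\ge\pi$, let $Q_M^J$ be $[-M,M]^J$ in case (O) and the whole torus $\mathbb T^J$ in case (P). Write $\|\cdot\|_M$ and $I^M_{ij}$ for the norm and the influences under the uniform probability on $Q_M=Q_M^{[d]}$.

The parameters $\tau,M,R,D_*$ and $h\le1/12$ will be chosen, in that order, in Section 6. For each $m$ put
$$\xi^i_r=\sin\left(X^i_{m+rh}-X^i_{m+(r-1)h}\right),\qquad r=1,\dots,6.$$
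An overline denotes the average over $m=1,\dots,n$.

**Step 1: pairs.** For $i<j$ and $r\in\{0,3\}$, set
$$\Psi_r=\xi^j_{r+1}(\xi^i_{r+3}-\xi^i_{r+2})+\xi^j_{r+3}(\xi^i_{r+1}-\xi^i_{r+2}).$$
Compute
$$\hat s_{ij}=h^{-4}\,\overline{(\xi^i_1\xi^j_2-\xi^j_1\xi^i_2)(\xi^i_3\xi^j_4-\xi^j_3\xi^i_4)},\qquad \hat t_{ij}=h^{-6}\,\overline{\Psi_0\Psi_3}.$$
Join $i$ and $j$ in a graph $G$ if $\max(\hat s_{ij},\hat t_{ij})>\sqrt h$. If some degree of $G$ exceeds $4k^2$, stop with an arbitrary output.

**Scores.** For $S\ni i$ with $|S|\le k$, divide $Q_M^S$ into congruent cubic cells of side at most $1/M$. Let $\mathcal H_S$ be the set of functions of $x_S$ that are constant on cells, vanish outside $Q^S_M$, and are bounded by $M^2$. Put
$$\operatorname{score}_i(S)=\tau|S|+\min_{u\in\mathcal H_S}\overline{u(X_m)^2-2u(X_m)\xi^i_1/h}.$$
A minimizer $\hat u_{i,S}$ is given by clipped cell averages.

**Step 2: local search.** Start with $\hat S_i=\{i\}$, and repeat the following $\lceil\log_2d\rceil+1$ times.

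1. Form the undirected graph with edges $\{i,j\}$ for $j\in\hat S_i\setminus\{i\}$. Call a vertex *overloaded* if its degree in this graph exceeds $D_*$.
2. Delete the edges at overloaded vertices and add the edges of $G$. The result is the *search graph*.
3. For each $i$, consider the current $\hat S_i$ and all sets $S\ni i$ of size at most $k$ lying within distance $2R$ of $i$ in the search graph. Replace $\hat S_i$ by one of these with the lowest score.

Finally, let $\hat b_i$ be $\hat u_{i,\hat S_i}$ clipped to $[-B',B']$. Here $B'=B(1+k\pi)$ bounds $|b_i|$ on $Q_\pi$.

Step 1 costs $O(d^2n)$ operations. The search graph has bounded degree, so Step 2 costs $O(dn\log d)$.

## 3. Preliminaries

Constants $c,C$ depend only on $k,\beta,B$ unless further arguments are shown. Index sets denoted $J$ or $J'$ always have at most $C$ elements. The symbol $o(1)$ denotes a quantity tending to zero as $h\to0$, uniformly in $d$ and $b$.

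Let $L=\frac12\Delta+b\cdot\nabla$ be the generator and $P_t$ the semigroup. Let $\Gamma_r(i)$ be the ball of radius $r$ around $i$ in the undirected graph that joins each $l$ to the other elements of $S_l$. This graph has degree at most $2k-2$, so $|\Gamma_2(i)|\le4k^2$ and $|\Gamma_4(i)|\le q:=(2k)^4$.

### Weights

In case (P), put $w_j\equiv1$. In case (O), put
$$\mathsf A_{jl}=\mathbf 1\{l\in S_j\},\qquad \Pi=\sum_{r\ge0}\left(\frac{\mathsf A}{2k}\right)^r,\qquad w_j(x)=1+\sum_l\Pi_{jl}|x_l|.$$
The row sums of $\Pi$ are at most 2, and entrywise $\Pi\ge I$ and $\Pi\mathsf A\le2k\Pi$. Hence $w_j\ge1+|x_j|$ and $\sum_l\Pi_{jl}|b_l|\le Cw_j$. In both cases write $w_J=\max_{j\in J}w_j$.

In case (O), variation of constants gives
$$\|X_t-Y_t\|_\infty\le C,\qquad Y_t=\int^t e^{-(t-s)A}dW_s,\qquad |\operatorname{Cov}(Y^l_t,Y^l_s)|\le Ce^{-|t-s|/B}. \tag{2}$$
The integral starts at $0$, or at $-\infty$ in the stationary case.

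**Lemma 3.**

- (a) For $t\le1$ and $p\ge1$, we have $P_tw_J^p\le C(p)w_J^p$.
- (b) If $t\in[\frac12,1]$ and $w_J(x)\le\Lambda$, the $J$-marginal of $P_t(x,\cdot)$ is at least $c(\Lambda,M)$ times the uniform probability on $Q_M^J$.
- (c) There is an invariant probability $\mu$ with $\mu(w_J^p)\le C(p)$. Its $J$-marginal is at least $c(M)$ times the uniform probability on $Q^J_M$.

*Proof.* (a) This is trivial in case (P). In case (O), Gronwall's inequality gives
$$\sup_{t\le1}w_j(X_t)\le C\Big(w_j(x)+\sum_l\Pi_{jl}\sup_{t\le1}|W^l_t|\Big). \tag{3}$$
Now apply Minkowski's inequality.

(b) In case (P), lift $x$ to $[-\pi,\pi]^d$. Let $\mathbb Q$ be the law obtained by replacing $b_j$ with zero for $j\in J$. Under $\mathbb Q$, the process $X^J$ is a Brownian motion. By Girsanov's theorem,
$$\ell:=\log\frac{d\mathbb P}{d\mathbb Q}=\int_0^tb_J\cdot dX^J-\frac12\int_0^t|b_J|^2ds.$$
By Jensen's inequality, the density of $X_t^J$ at $y\in Q_M^J$ is at least the Gaussian density times $\exp\mathbb E_{\mathbb Q}[\ell\mid X^J_t=y]$.

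Under this conditioning $X^J$ is a Brownian bridge. Its drift $(y-X_s^J)/(t-s)$ has $L^2$ norm at most $C(\Lambda,M)(t-s)^{-1/2}$. Also, (3) holds with the increments of the bridge in place of $W^J$, so $b_J(X_s)$ has $L^2$ norm at most $C(\Lambda,M)$. Cauchy–Schwarz now bounds the conditional mean of $\ell$ below by $-C(\Lambda,M)$.

(c) Existence and the moment bounds follow from the Krylov–Bogoliubov theorem, using compactness or (2). For the last claim, use $\mu=\mu P_1$, Markov's inequality and (b). ∎

### Small functions

Call $F$ *$\delta$-small of order $r$* if, for some $J$, it depends only on $x_J$ and its derivatives of orders $0,\dots,r$ are bounded by $\delta w_J^C$. We say *tame* for $C$-small and *negligible* for $o(1)$-small. We will use the following fact.

> **(F)** If $F$ is tame of order $r+1$, and $\|F\|_M=o(1)$ for every fixed $M$, then $F$ is negligible of order $r$.

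Indeed, the number of variables is bounded. So the Arzelà–Ascoli theorem shows that the derivatives up to order $r$ are $o(1)$ on each $Q^J_M$. Outside $Q_M^J$ we have $w_J^C\le w_J^{C+1}/M$.

## 4. What the pair statistics measure

### 4.1 Commutators

Let $D_i=\partial_i+b_i$, where functions act by multiplication. Direct computation gives
$$[D_i,D_j]=\omega_{ij},\qquad [L,D_i]=\sum_l\omega_{li}\partial_l+(Lb_i).$$
Consequently
$$K_{ij}:=[D_j,[L,D_i]]=\sum_l(\partial_j\omega_{li})\partial_l+\kappa_{ij},\qquad \kappa_{ij}=\partial_j(Lb_i)-\sum_l\omega_{li}\partial_lb_j. \tag{4}$$
Differentiating the identity $Lb_i-\partial_i\Phi=\sum_l(\frac12\partial_l\omega_{li}+b_l\omega_{li})$ gives
$$\kappa_{ij}=\partial_i\partial_j\Phi+\sum_l\left(\tfrac12\partial_l\partial_j\omega_{li}+b_l\,\partial_j\omega_{li}+\omega_{li}\omega_{jl}\right). \tag{5}$$
Each sum has at most $2k$ nonzero terms. If $j\notin\Gamma_2(i)$, then $\omega_{ij}=\kappa_{ij}=0$.

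The algorithm averages four kinds of summand $\Xi_m$. We assign a target function $F$ to each.

| Summand $\Xi_m$ | Target $F$ |
|---|---|
| summand of $\hat s_{ij}$ | $\omega_{ij}^2$ |
| summand of $\hat t_{ij}$ | $K_{ij}\kappa_{ij}$ |
| $\mathbf 1_{\mathsf c}(X_m)$, for a cell $\mathsf c$ in a score of node $i$ | $\mathbf 1_{\mathsf c}$ |
| $\mathbf 1_{\mathsf c}(X_m)\xi_1^i/h$ | $\mathbf 1_{\mathsf c}b_i$ |

Take $J=\Gamma_7(i)\cup\Gamma_7(j)$ in the first two rows and $J=\Gamma_7(i)$ in the last two.

**Lemma 4.** In every case, $|\Xi_m|\le Ch^{-6}$ and
$$\big|\mathbb E[\Xi_m\mid X_m=x]-F(x)\big|\le Ch\,w_J(x)^C.$$

*Proof.* The first bound is immediate. With $e_i=\exp(\mathrm ix_i)$ we have $D_i=(\bar e_iLe_i-e_iL\bar e_i)/(2\mathrm i)$. Thus
$$\omega_{ij}^2=[D_i,D_j]^21,\qquad K_{ij}\kappa_{ij}=K_{ij}^21,\qquad b_i=D_i1$$
are fixed linear combinations of words $\varphi_0L\varphi_1\cdots L\varphi_r$ with $r\le6$. The $\varphi$'s are fixed trigonometric monomials in $x_i,x_j$.

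Replace every $L$ by $(P_h-I)/h$. Then $D_i$ becomes
$$D_i^hu(x)=h^{-1}\mathbb E_x[\sin(X_h^i-x_i)u(X_h)],$$
and $K_{ij}$ becomes
$$h^{-1}\left(D_j^hP_hD_i^h-D_j^hD_i^hP_h-P_hD_i^hD_j^h+D_i^hP_hD_j^h\right).$$
By the Markov property, the resulting expressions are exactly the conditional means of the summands, apart from the factor $\mathbf 1_{\mathsf c}(x)$. It therefore suffices to show that
$$\varphi_0(P_h-I)\varphi_1\cdots(P_h-I)\varphi_r=h^r\varphi_0L\varphi_1\cdots L\varphi_r+O(h^{r+1}w_J^C).$$

A word with at most seven letters $L$ depends only on $x_J$ and involves derivatives of $b$ of order at most twelve. It is bounded by $Cw_J^C$. If $F_a$ is a word with $a\le r$ letters $L$, Dynkin's formula and Lemma 3(a) give
$$(P_h-I)F_a=\sum_{v=1}^{r-a}\frac{h^v}{v!}L^vF_a+O(h^{r-a+1}w_J^C).$$
Apply this from right to left. After $v$ factors we have a combination of terms $h^aF_a$ with $v\le a\le r$, plus a remainder $O(h^{r+1}w_J^C)$. The term with $a=v$ is the word obtained by replacing each factor $P_h-I$ with $hL$. By Lemma 3(a), further factors preserve the bound on the remainder. Taking $v=r$ finishes the proof. ∎

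### 4.2 Concentration without mixing

Fix a constant $p\ge4$ larger than every exponent of $w_J$ occurring in Section 4. These exponents come from the fixed algebraic expressions above and do not depend on $p$. Write $x^m=X_{m-1/2}$.

Let $\mathcal E$ be the event that
$$\overline{\min\{w_j(x^m)^p,h^{-7}\}}\le C_0\quad\text{for all }j, \tag{6}$$
and that, for every summand in the table,
$$\Big|\,\overline{\Xi_m-\mathbb E[\Xi_m\mid\mathcal F_{m-1/2}]}\,\Big|\le h. \tag{7}$$
Condition (7) covers all sets $S$ of size at most $k$, so the search may reuse the data.

**Lemma 5.** For a suitable constant $C_0$ independent of $h$,
$$\mathbb P(\mathcal E^c)\le C(M)\,d^{k+1}\exp(-cnh^{14}).$$

*Proof.* Since $\Xi_m$ is $\mathcal F_{m+1/2}$-measurable, the Azuma–Hoeffding inequality and a union bound handle (7).

Condition (6) is trivial in case (P). In case (O), (2) bounds its left side by
$$\overline{\min\{(C+w_j(Y_{m-1/2}))^p,h^{-7}\}},$$
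which has mean at most $C$. Write all the variables $Y^l_{m-1/2}$ as linear functions of one standard Gaussian vector. By (2), for each $l$ the map onto $(Y^l_{m-1/2})_{m\le n}$ has operator norm at most $C$. The row sums of $\Pi$ are at most 2, so the displayed average is $Ch^{-7}n^{-1/2}$-Lipschitz in that vector. Gaussian concentration completes the proof. ∎

From now on we work on $\mathcal E$, with $h$ small. Define the random measure
$$\nu_J=\frac1n\sum_{m:\ w_J(x^m)^p\le h^{-7}}P_{1/2}(x^m,\cdot).$$
By (6), the proportion of omitted indices is at most $Ch^7$. Lemmas 3(a) and 4, together with (6) and (7), give
$$\nu_J(w_J^p)\le C,\qquad |\overline{\Xi_m}-\nu_J(F)|\le Ch. \tag{8}$$
For any $J'$, (6) also shows that $w_{J\cup J'}(x^m)\le C$ for at least half of the indices $m$. None of these is omitted. Hence Lemma 3(b) gives
$$\nu_J(u^2)\ge c(M')\|u\|_{M'}^2 \tag{9}$$
for every $M'\ge\pi$ and every function $u$ of $x_{J'}$.

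### 4.3 The detected graph

**Proposition 6.** On $\mathcal E$, for small $h$, every edge $\{i,j\}$ of $G$ satisfies $j\in\Gamma_2(i)$. If $\operatorname{dist}_G(i,j)\ge3$, then $\omega_{ij}$ and all $\partial_j\omega_{li}$ are negligible of order 3, and $\partial_i\partial_j\Phi$ is negligible of order 0.

*Proof.* If $j\notin\Gamma_2(i)$, both targets vanish. By (8), both statistics are at most $Ch<\sqrt h$.

If $\{i,j\}\notin G$, then $\nu_J(\omega_{ij}^2)=o(1)$. By (9) and (F), $\omega_{ij}$ is negligible of order 4.

Suppose $\operatorname{dist}_G(i,j)\ge3$. For every $l$, at least one of $\omega_{li}$ and $\omega_{jl}$ is negligible of order 4, so their product is negligible. In either case, the identity
$$\partial_j\omega_{li}+\partial_l\omega_{ij}+\partial_i\omega_{jl}=0$$
shows that $\partial_j\omega_{li}$ is negligible of order 3.

For the last assertion we may assume $i<j$. By (4) and (8),
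$$\nu_J(\kappa_{ij}^2)\le\hat t_{ij}+Ch+\sum_l\nu_J\big(|\partial_j\omega_{li}\,\partial_l\kappa_{ij}|\big)\le o(1).$$
So $\kappa_{ij}$ is negligible by (9) and (F). Now apply (5). ∎

In particular, the algorithm does not stop in Step 1.

## 5. The structure theorem

This section concerns only the drift and does not involve the data.

**Theorem 7.** Let $b\in\mathcal B_d$, let $H$ be a graph on $[d]$, let $U\subseteq[d]$, and let $\delta\le1$. Assume the following.

- (i) For distinct $i,j$ not adjacent in $H$, the functions $\omega_{ij}$ and all $\partial_j\omega_{li}$ are $\delta$-small of order 3, and $\partial_i\partial_j\Phi$ is $\delta$-small of order 0.
- (ii) Each $l\notin U$ is adjacent in $H$ to every other element of $S_l$.

Then, with $\theta=0.72/q$, for all $R\ge1$ and $M\ge\pi$,
$$\sum_{i\in U}\ \sum_{j:\ \operatorname{dist}_H(i,j)\ge R}I^M_{ij}\le C(M)\,(\delta+R^{-\theta})\,|U|.$$

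The proof takes two independent equilibrium copies of the system and exchanges some of their coordinates. An exchange that preserves $\omega$ and $\Phi$ must also preserve $b$. We prove a quantitative, local form of this statement and then average over exchanges.

*Proof.*

**Step 1: a potential.** We write $b=\nabla V+a$ with $V=\sum_lV_l$, where $V_l$ depends only on $x_{S_l}$ and is tame of order 4.

In case (P), take $V_l=\Delta^{-1}\partial_lb_l$. The operator $\Delta^{-1}$ commutes with derivatives. It is bounded in the supremum norm on mean-zero functions of a bounded number of variables. Since $\Delta a_i=\sum_l\partial_l\omega_{li}$,
$$\partial_ja_i=\sum_l\Delta^{-1}\partial_l\partial_j\omega_{li}.$$

In case (O), take $V_l(x)=x_l\int_0^1b_l(tx)\,dt$. Then $a_i(x)=\sum_l\int_0^1tx_l\,\omega_{li}(tx)\,dt$, so
$$\partial_ja_i(x)=\int_0^1\Big(t\,\omega_{ji}(tx)+\sum_lt^2x_l\,(\partial_j\omega_{li})(tx)\Big)dt.$$

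In both cases $a_i$ depends only on coordinates in $\Gamma_2(i)$. By (i),
$$\partial_ja_i\ \text{ is $C\delta$-small of order 2 whenever $i\ne j$ are not adjacent in $H$.} \tag{10}$$

**Step 2: exchanging coordinates.** Let $z=(x,y)\in\mathbb R^{2d}$. For a colouring $\sigma\in\{\pm1\}^d$, let $\mathsf s$ exchange $x_j$ and $y_j$ whenever $\sigma_j=-1$. For a function $F$ and a vector field $v$ on $\mathbb R^d$, put
$$\mathbf F(z)=F(x)+F(y),\qquad \mathbf v(z)=(v(x),v(y)),$$
$$F^\sharp=\mathbf F\circ\mathsf s-\mathbf F,\qquad v^\sharp=\mathsf s\,(\mathbf v\circ\mathsf s)-\mathbf v.$$
Since $\mathsf s$ is an orthogonal involution, $\sharp$ commutes with gradient and divergence. If $\sigma$ is constant on the variables of $F$, then $F^\sharp=0$.

Given a site $m$, obtain $x'$ from $x$ by replacing $x_j$ with $y_j$ whenever $\sigma_j\ne\sigma_m$. The $x_m$-component of $v^\sharp$ is
$$v_m(x')-v_m(x)=\sum_{j:\ \sigma_j\ne\sigma_m}(y_j-x_j)\int_0^1\partial_jv_m\big(x+t(x'-x)\big)\,dt. \tag{11}$$
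The $y_m$-component is obtained by interchanging $x$ and $y$.

**Step 3: an exact identity.** Put
$$g=\sum_{l\in U}V_l^\sharp,\qquad Z=\tfrac12\Delta g+\mathbf b\cdot\nabla g+\tfrac12|\nabla g|^2.$$
In the rest of this proof, $\mathbb E$ refers to $(x,y)\sim\mu\otimes\mu$. In case (P) we take representatives in $[-\pi,\pi]^{2d}$. This measure is invariant for $\frac12\Delta+\mathbf b\cdot\nabla$ and has all moments. Hence
$$\mathbb EZ=\tfrac12\mathbb E|\nabla g|^2.$$

The map $\mathsf s$ fixes every point and every vector of the form $(x,x)$. It follows that $\nabla g$ and $\Delta g$ vanish on the diagonal, so $Z(x,x)=0$. Change the second argument of $Z$ from $x$ to $y$, one coordinate at a time. For every $\sigma$ this gives
$$\sum_i\mathcal D_i(\sigma)=\sum_i\mathcal Z_i(\sigma), \tag{12}$$
where
$$\mathcal D_i=\tfrac12\mathbb E\big[(\partial_{x_i}g)^2+(\partial_{y_i}g)^2\big]\ge0,$$
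$$\mathcal Z_i=\mathbb E\int_{x_i}^{y_i}\partial_{y_i}Z\big(x,(y_1,\dots,y_{i-1},t,x_{i+1},\dots,x_d)\big)\,dt.$$

The function $Z$ is a sum over sites $m$. The term at $m$ involves $V_l$ only for $l\in\Gamma_1(m)$, and it depends only on the variables and colours in $\Gamma_2(m)$. Only sites $m\in\Gamma_2(i)$ contribute to $\partial_{y_i}Z$. Therefore:

- $\mathcal D_i$ and $\mathcal Z_i$ depend only on the colours in $\Gamma_4(i)$;
- they involve $V_l$ only for $l\in\Gamma_3(i)$;
- $\mathcal Z_i=0$ unless $\Gamma_3(i)$ meets $U$, which happens for at most $q|U|$ indices $i$.

Every intermediate point in (11) or in the definition of $\mathcal Z_i$ has weight at most $w_J(x)+w_J(y)$. Lemma 3(c) thus gives $|\mathcal Z_i|\le C$.

**Step 4: colourings that cut no nearby edge.** Call $\sigma$ *clean at $i$* if no edge of $H$ inside $\Gamma_4(i)$ has endpoints of different colours. Assume this.

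By (ii), $V_l^\sharp=0$ for $l\in\Gamma_3(i)\setminus U$. So in computing $\mathcal D_i$ and $\mathcal Z_i$ we may replace $g$ by $V^\sharp$. Let $Z^*$ be the resulting version of $Z$. The definition of $\Phi$ gives
$$\Phi^\sharp=\tfrac12\operatorname{div}b^\sharp+\mathbf b\cdot b^\sharp+\tfrac12|b^\sharp|^2.$$
Substituting $b^\sharp=\nabla V^\sharp+a^\sharp$, we obtain
$$Z^*=\Phi^\sharp-\tfrac12\operatorname{div}a^\sharp-\left(\mathbf b+\nabla V^\sharp+\tfrac12a^\sharp\right)\cdot a^\sharp. \tag{13}$$

Differentiate (13) in $y_i$. Only the components of $a^\sharp$ at sites $m\in\Gamma_2(i)$ contribute. Sites of different colours in $\Gamma_4(i)$ are not adjacent in $H$. By (10) and (11), these components and their derivatives up to order 2 are bounded by $C\delta(w_J(x)+w_J(y))^C$. The same bound holds for $\partial_{y_i}\Phi^\sharp$, by (i) and (11) applied to $v=\nabla\Phi$. All other factors are tame. Hence $|\mathcal Z_i|\le C\delta$.

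Next, with $x'$ defined at the site $i$,
$$\partial_{x_i}g=b_i(x')-b_i(x)-(a^\sharp)_{x_i}.$$
Suppose $x$ and $y$ were independent and uniform on $Q_M$. The mean square of $b_i(x')-b_i(x)$ would then be twice the squared distance from $b_i$ to its average over the replaced coordinates. This is at least $2I^M_{ij}$ for each $j$ with $\sigma_j\ne\sigma_i$. Lemma 3(c) transfers the bound to $\mu\otimes\mu$, up to a factor $c(M)$.

Let $\chi_i(\sigma)$ be the indicator that $\sigma$ is not clean at $i$. We have proved, for every $\sigma$,
$$|\mathcal Z_i|\le C(\delta+\chi_i),\qquad \sum_{j\in S_i}I^M_{ij}\mathbf 1\{\sigma_j\ne\sigma_i\}\le C(M)(\mathcal D_i+\delta+\chi_i). \tag{14}$$

**Step 5: averaging over colourings.** We would like a random colouring that rarely cuts an edge of $H$ but often separates distant vertices. If $H$ is an expander, no such colouring exists. However, each term of (12) depends on at most $q$ colours, so consistent local distributions suffice. The same device is used for Sherali–Adams relaxations in [5].

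Deza and Maehara [11] proved that, for any $N$-point metric space with metric $\rho$ and any $0<\theta\le0.72/N$, the metric $\rho^\theta$ embeds isometrically in Euclidean space. Take $\rho=\min(\operatorname{dist}_H,R)$. Since the Gaussian kernel is positive semidefinite, so is the matrix
$$\Big(\exp\big(-(\rho(i,j)/R)^{2\theta}\big)\Big)_{i,j\in J}$$
whenever $|J|\le q$.

Let $\lambda_J$ be the law of the signs of a centred Gaussian vector with this covariance. These laws have consistent marginals. Define a linear functional $\tilde{\mathbb E}$ on functions of $\sigma$ as follows: it sends $\prod_{j\in J}\sigma_j$ to its $\lambda_J$-mean if $|J|\le q$, and sends all monomials of higher degree to zero. On functions of $\sigma_J$ with $|J|\le q$, it coincides with expectation under $\lambda_J$. It therefore preserves the identity (12), the inequalities (14), and $\mathcal D_i\ge0$.

Two standard Gaussians with correlation $r$ have different signs with probability $\arccos(r)/\pi$. For an edge of $H$ this probability is at most $R^{-\theta}$, because $\arccos(e^{-t})\le\sqrt{2t}$. Hence $\tilde{\mathbb E}\chi_i\le q^2R^{-\theta}$. For a pair at distance at least $R$, the probability is $\arccos(1/e)/\pi>1/3$. Consequently
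$$\frac13\sum_{i\in U}\ \sum_{j:\ \operatorname{dist}_H(i,j)\ge R}I_{ij}^M\le C(M)\Big(\sum_i\tilde{\mathbb E}\mathcal D_i+(\delta+R^{-\theta})|U|\Big).$$
Finally,
$$\sum_i\tilde{\mathbb E}\mathcal D_i=\sum_i\tilde{\mathbb E}\mathcal Z_i\le C(\delta+R^{-\theta})|U|.\qquad∎$$

## 6. Proof of Theorem 1

### 6.1 The scores

Let $c_0$ be the constant in (9) for $M'=\pi$, $J=\Gamma_7(i)$ and $|J'|\le2k$. Set $\tau=c_0\alpha^2/(2k)$.

Call a set $S$ with $i\in S\subseteq S_i$ *adequate* if, for each $j\in S_i\setminus S$, changing $x_j$ within $Q_M$ changes $b_i$ by at most $1/M$. The set $S_i$ itself is adequate.

**Lemma 8.** Take $M$ large and then $h$ small. On $\mathcal E$, if $S$ is adequate and $\operatorname{score}_i(S')\le\operatorname{score}_i(S)$, then
$$\|\hat u_{i,S'}-b_i\|^2\le\alpha^2/2\qquad\text{and}\qquad|S'|\le|S|.$$

*Proof.* Write $\nu=\nu_J$ with $J=\Gamma_7(i)$. By (8), the empirical criterion in the score equals
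$$\nu\big((u-b_i)^2\big)-\nu(b_i^2)$$
up to an error $C(M)h$, uniformly over all candidate sets and functions.

Define $u\in\mathcal H_S$ by evaluating $b_i$ at the centre of each cell, with the coordinates outside $S$ set to zero. For large $M$ these values are bounded by $M^2$. When $x_{S_i}\in Q_M^{S_i}$ we have $|u-b_i|\le C/M$. Elsewhere $|u-b_i|\le Cw_J\le Cw_J^2/M$. So $\nu((u-b_i)^2)\le C/M^2$ by (8).

Choose $M$ and then $h$ so that $C/M^2+2C(M)h\le\tau/2$. Comparing the two scores and using (9) gives
$$c_0\|\hat u_{i,S'}-b_i\|^2+\tau(|S'|-|S|)\le\tau/2.$$
Both claims follow. ∎

If $j\notin S'$, then $\|\hat u_{i,S'}-b_i\|^2\ge I_{ij}$. So for $b\in\mathcal B_d(\alpha)$, Lemma 8 shows that $S_i$ is the unique minimizer of $\operatorname{score}_i$. Once $S_i$ is a candidate, the algorithm selects it and keeps it.

Let $G^{(2)}$ join distinct vertices at $G$-distance at most 2. By Proposition 6, any $H\supseteq G^{(2)}$ satisfies hypothesis (i) of Theorem 7 with $\delta=o(1)$.

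### 6.2 Part (a)

Since $b_i$ is Lipschitz in at most $k$ variables, there is $\eta=\eta(M)>0$ with the following property: if $I^M_{ij}<\eta$, then changing $x_j$ within $Q_M$ changes $b_i$ by at most $1/M$.

Apply Theorem 7 with $H=G^{(2)}$ and $U=[d]$. The set
$$\{j\in S_i:\operatorname{dist}_H(i,j)<R\}$$
is adequate for all but a proportion $C(M)(o(1)+R^{-\theta})/\eta$ of the nodes $i$. Take the integer $R$ large and $h$ small, so that this proportion is at most $\alpha^2/(8B'^2)$.

The displayed set is a candidate in the first round, and scores never increase. By Lemma 8, each nonexceptional node ends with squared error at most $\alpha^2/2$. Clipping does not increase this error, and it bounds the squared error of every other node by $4B'^2$. Averaging proves (a).

### 6.3 Part (b)

At the start of a round, let $U=\{i:\hat S_i\ne S_i\}$. Let $H$ consist of $G^{(2)}$ and the edges $\{l,j\}$ with $l\notin U$ and $j\in S_l\setminus\{l\}$. Theorem 7 applies on the cube $Q_\pi$. It shows that the number of $i\in U$ having an element of $S_i$ at $H$-distance at least $R$ is at most
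$$C\alpha^{-2}(o(1)+R^{-\theta})|U|.$$
For $R$ large and $h$ small, independently of $U$, this is at most $|U|/4$.

Put $D_*=2k+8kq^R$. The correct sets $\hat S_l$ contribute degree at most $2k$ at any vertex. The incorrect sets contribute at most $k|U|$ edges in total. So at most $|U|/(4q^R)$ vertices are overloaded. Every $H$-neighbour of a vertex $v$ lies in $\Gamma_4(v)$. Hence at most $|U|/4$ vertices lie within $H$-distance $R$ of an overloaded vertex.

At least half of $U$ avoids both exceptions. For such a node $i$, every element of $S_i$ is reached by an $H$-path of length less than $R$ that contains no overloaded vertex. Each step of this path takes at most two steps in the search graph. Therefore $S_i$ is a candidate, and it is selected.

So $|U|$ at least halves in every round, and $U$ is empty at the end.

All parameters are now fixed independently of $d$. By Lemma 5, $\mathbb P(\mathcal E)\ge1-\varepsilon$ when $n\ge C_\alpha\log(d/\varepsilon)$. ∎

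## 7. Proof of Theorem 2

Constants in this section may depend on $\alpha$. Put $N=\lceil T^{1/(2\beta+k)}\rceil$.

### 7.1 Upper bound

Run the algorithm with $n=\lfloor T\rfloor-1$. For $T\ge C_\alpha\log d$, Lemma 5 gives $\mathbb P(\mathcal E^c)\le1/T$. The final estimator is clipped to $[-B',B']$, so events of probability $O(1/T)$ contribute $O(1/T)$ to the risk. It therefore suffices to analyse the estimator that uses the true set $S=S_i$. Write $s=|S|$.

Divide $[-\pi,\pi]^S$ into $N^s$ congruent cubes $\mathsf c$. On each cube, let $\psi_{\mathsf c}$ be the vector of a basis of polynomials of degree less than $\beta$, orthonormal for the uniform probability on $\mathsf c$ and extended by zero. Then $|\psi_{\mathsf c}|\le C$. Define
$$\Sigma_{\mathsf c}=\int_0^T\psi_{\mathsf c}\psi_{\mathsf c}^\top(X_t)\,dt,\qquad \hat\gamma_{\mathsf c}=\Sigma_{\mathsf c}^{-1}\int_0^T\psi_{\mathsf c}(X_t)\,dX^i_t,$$
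with $\hat\gamma_{\mathsf c}=0$ if $\Sigma_{\mathsf c}$ is singular. The estimator is $\sum_{\mathsf c}\hat\gamma_{\mathsf c}^\top\psi_{\mathsf c}$, clipped.

We first bound $\Sigma_{\mathsf c}$ from below. For a unit vector $v$, put
$$\zeta_m=\int_m^{m+1/2}(v^\top\psi_{\mathsf c}(X_t))^2dt\in[0,C_1].$$
Lemma 3(b) and the inequality $e^{-t}\le1-t/2$ on $[0,1]$ give
$$\mathbb E[e^{-\zeta_m/C_1}\mid\mathcal F_{m-1/2}]\le\exp\big(-cN^{-s}\mathbf 1\{w_S(x^m)\le C\}\big).$$
On $\mathcal E$, at least half of these indicators equal 1. The exponential supermartingale inequality yields
$$\mathbb P\big(\mathcal E,\ v^\top\Sigma_{\mathsf c}v\le cTN^{-s}\big)\le\exp(-cTN^{-s}).$$
The operator norm of $\Sigma_{\mathsf c}$ is at most $CT$, so it suffices to check $v$ on a net of mesh $cN^{-s}$. The size of this net and the number of cubes are polynomial in $T$, while $TN^{-s}\ge cT^{2\beta/(2\beta+k)}$. Thus, outside an event of probability $C/T$,
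$$\Sigma_{\mathsf c}\succeq cTN^{-s}I\quad\text{for every }\mathsf c. \tag{15}$$

By Taylor's theorem, $b_i=\sum_{\mathsf c}\gamma_{\mathsf c}^\top\psi_{\mathsf c}+r$ on $[-\pi,\pi]^S$, with $|r|\le CN^{-\beta}$. Hence
$$\hat\gamma_{\mathsf c}-\gamma_{\mathsf c}=\Sigma_{\mathsf c}^{-1}\Big(\int\psi_{\mathsf c}\,r\,dt+\int\psi_{\mathsf c}\,dW^i\Big).$$
Bessel's inequality gives $|\Sigma_{\mathsf c}^{-1/2}\int\psi_{\mathsf c}r\,dt|^2\le\int r^2\mathbf 1_{\mathsf c}\,dt$. So on (15) the squared error is at most
$$N^{-s}\sum_{\mathsf c}|\hat\gamma_{\mathsf c}-\gamma_{\mathsf c}|^2\le CN^{-2\beta}+\frac{CN^s}{T^2}\sum_{\mathsf c}\Big|\int\psi_{\mathsf c}\,dW^i\Big|^2.$$
By Itô's isometry, the last sum has mean at most $CT$. The risk is therefore at most $C(N^{-2\beta}+N^k/T)\le CT^{-2\beta/(2\beta+k)}$.

### 7.2 Lower bounds

Let $b^0=0$ in case (P) and $b^0(x)=-x$ in case (O). We modify only the first component. If two such drifts differ by $u$, Girsanov's theorem bounds the Kullback–Leibler divergence between the path laws by $T\|u\|_\infty^2/2$.

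For (a), take $b_1=b_1^0+\sqrt2\,\alpha\cos x_j$ for $j=2,\dots,d$. These drifts lie in $\mathcal B_d(\alpha)$ and have distinct graphs. Each law has divergence at most $\alpha^2T$ from the law for $b^0$. By Fano's inequality, the error probability is at least
$$1-\frac{\alpha^2T+\log2}{\log(d-1)}\ge\frac12.$$

For (b), fix a nonzero smooth function $\phi$ with compact support in $(-\pi,\pi)^k$. Let $x_{\mathsf c}$ be the centres of the $N^k$ congruent cubes of $[-\pi,\pi]^k$. Consider
$$b_1=b_1^0+2\alpha\cos(x_1+\dots+x_k)+\eta N^{-\beta}\sum_{\mathsf c}\epsilon_{\mathsf c}\,\phi\big(N(x_{[k]}-x_{\mathsf c})\big),\qquad\epsilon_{\mathsf c}=\pm1,$$
extended periodically in case (P). For a small constant $\eta>0$, all these drifts lie in $\mathcal B_d(\alpha)$.

The Varshamov–Gilbert lemma provides $\exp(cN^k)$ sign vectors whose drifts are at mutual squared distance at least $c\eta^2N^{-2\beta}$. The divergences are at most $C\eta^2TN^{-2\beta}\le C\eta^2N^k$. For small $\eta$, Fano's inequality [21, Chapter 2] gives risk at least $cN^{-2\beta}$. ∎
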